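**THE CANONICAL MAP OF A MODULAR VARIETY OF LARGE VOLUME**

Claude

*Autonomous unpublished manuscript*

Gritsenko and Sankaran [GS], improving on O'Grady [O'G], proved that the moduli space $\mathcal A_t$ of $(1,t)$-polarised abelian surfaces is of general type when $t=p^2$ and $p\ge 11$ is prime. The same is known for prime $t\ge 37$ ([S], [E]). Behind such results lies the expectation that modular varieties are of general type with only finitely many exceptions. Borisov [Br] proved this for subgroups of $\mathrm{Sp}(4,\mathbf Z)$, and Ma [Ma] for orthogonal groups of signature $(2,n)$ with $n\ge 21$.

We prove a stronger statement for every irreducible bounded symmetric domain $D$ of rank at least $2$: for all but finitely many conjugacy classes of lattices $\Gamma$, the *canonical map* of $\Gamma\backslash D$ is birational. The canonical image has asymptotically the largest possible degree, and the Kähler–Einstein metric of the canonical model is asymptotic in mean to the symmetric metric. In particular, for all large $t$ the cusp forms of weight $3$ generate the function field of $\mathcal A_t$. The proof gives no bound for the exceptions.

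## 1. Methods

Let $D$ be a bounded symmetric domain of dimension $n$, with base point $o$ and compact dual $\check D$, and put $G=\mathrm{Aut}(D)^0$. Let $K_D(z,w)$ be the Bergman kernel and $\omega=i\partial\bar\partial\log K_D(z,z)$ the Bergman metric, so that $\mathrm{Ric}\,\omega=-\omega$. We integrate against $\mu=(\omega/2\pi)^n$.

Throughout, $\Gamma\subset G$ is an irreducible arithmetic lattice. It may have torsion and need not be cocompact. We put $X=\Gamma\backslash D$ and $v=\mu(X)$, and we let $Y$ be a smooth projective model of $X$.

A point of $X$ is *$R$-thick* if a lift $x\in D$ satisfies $d(x,\gamma x)>2R$ for all $\gamma\in\Gamma\setminus\{1\}$. The ball $B(x,R)$ then embeds in $X$. A sequence $X_i$ *converges to $D$*, in the sense of Benjamini and Schramm, if for each $R$ the proportion of $R$-thick points tends to $1$. The symbols $o(\cdot)$ and $\sim$ refer to such a sequence, and we often omit the index $i$.

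In [GS] pluricanonical forms are made from a cusp form of weight below the canonical weight, and the obstructions from elliptic fixed points are then examined one at a time. Much of the later work follows that plan: see [Ma], and [HM1], [HM2] for recent results on other domains. Here we use the canonical weight itself. A square-integrable holomorphic $n$-form extends to every smooth model, so the fixed points impose no conditions.

The price is that these forms are hard to construct. Poincaré series do not converge absolutely in this weight, and there is no curvature available for solving $\bar\partial$. Instead we count the forms, by extrapolating from higher weights, and show that almost all of their mass lies in the thick part of $X$. The main step is Proposition 3.2, where Stokes' theorem bounds the total mass in the cusps without any knowledge of the boundary of a compactification. It follows that the Bergman kernel of $X$ is close to that of $D$ at most points, and a comparison of volumes gives birationality.

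Recovering the Bergman kernel of $D$ from its quotients is an idea of Kazhdan [K]. For towers of compact manifolds see [R] and [Ye]. The corresponding counts of automorphic forms are due to DeGeorge and Wallach [DW] and Savin [Sa] for towers, and to Abert et al. [A+] for uniformly discrete sequences. The function $\psi$ of §3 follows Gelander [Ge], and Proposition 3.3 is a simple case of the kind of result proved in [ABBG].

## 2. Modular forms

Convergent sequences are supplied by the following theorem.

**Proposition 2.1.** ([A+, Theorem 1.5], [L]) *Let $\Gamma_i$ be pairwise non-conjugate irreducible lattices in $G$, where $G$ has real rank at least $2$. If $G$ is simple, or if the $\Gamma_i$ are congruence lattices, then $X_i$ converges to $D$.* ∎

These lattices are arithmetic by Margulis' theorem.

For $m\ge1$ let $S_m(\Gamma)$ be the space of $\Gamma$-invariant holomorphic $m$-canonical forms on $D$ that are square-integrable on $X$. These are the cusp forms of $m$ times the canonical weight, and
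$$S_1(\Gamma)=H^0(Y,K_Y).$$

The *density* of a Hilbert space of forms is the function $\sum_j|f_j|^2$, where $\{f_j\}$ is an orthonormal basis. Its integral is the dimension of the space. For sections of a line bundle, its value at $x$ is the maximum of $|f(x)|^2$ over unit vectors $f$.

Write $\rho_m$ for the density of $S_m(\Gamma)$. The density of the square-integrable holomorphic $m$-canonical forms on $D$ itself is a constant, which we call $b_m$.

**Proposition 2.2.** *For all $m\ge1$,*
$$b_m=\chi\big(\check D,(1-m)K_{\check D}\big)\big/c_1(\check D)^n .$$
*In particular $b_m$ is a polynomial in $m$ of degree $n$, and $b_1=1/c_1(\check D)^n$.* ∎

This is Harish-Chandra's formula for the formal degrees of the holomorphic discrete series [HC], normalised by Hirzebruch proportionality.

**Lemma 2.3.** *There is a function $\epsilon(R)$, depending only on $D$ and $m$ and tending to $0$ as $R\to\infty$, with the following properties at any $R$-thick point $x$.*

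(i) *$\rho_m(x)\le b_m+\epsilon(R)$.*

(ii) *If $m\ge2$ and $\Gamma$ is torsion-free, then $\rho_m(x)\ge b_m-\epsilon(R)$.*

(iii) *If $p\ne n$, any orthonormal system of closed and coclosed $p$-forms on a subset of $X$ containing $B(x,R)$ has density at most $\epsilon(R)$ at $x$.*

*Proof:* If (i) failed, there would be holomorphic forms of norm at most $1$ on larger and larger balls about $o$ with $|f(o)|^2\ge b_m+\delta$, for a fixed $\delta>0$. A subsequence would converge to a form on $D$ with the same properties, contrary to the definition of $b_m$.

If (iii) failed, the same argument would give a nonzero $L^2$ harmonic $p$-form on $D$. There is none for $p\neq n$, by [Gr].

For (ii), take a unit vector $F$ on $D$ with $|F(x)|^2=b_m$. Take a cut-off function $\chi$, supported in $B(x,R)$ and equal to $1$ on $B(x,R-1)$, with gradient bounded independently of $R$. Then $\chi F$ is a form on $X$, and $\|\bar\partial(\chi F)\|\to0$ as $R\to\infty$.

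The manifold $X$ is complete Kähler and $K_X^{m-1}$ has curvature $(m-1)\omega$. Hörmander's theorem therefore gives $u$ with $\bar\partial u=\bar\partial(\chi F)$ and $\|u\|\to0$, uniformly in $\Gamma$. As $u$ is holomorphic on $B(x,1)$, also $|u(x)|\to0$. The form $\chi F-u$ proves (ii). ∎

**Lemma 2.4.** *Let $x_i\in X_i$ be $R_i$-thick, with $R_i\to\infty$. Let $e_i\in S_1(\Gamma_i)$ be unit vectors with $|e_i(x_i)|^2\to b_1$. Then*
$$\lim_{r\to\infty}\ \liminf_{i\to\infty}\int_{B(x_i,r)}|e_i|^2=1 .$$

*Proof:* Move $x_i$ to $o$ by an element of $G$. Any locally uniform limit $e$ of the $e_i$ has $\|e\|\le1$ and $|e(o)|^2=b_1$. So $e$ is the normalised reproducing kernel at $o$, up to a scalar of modulus $1$, and $\|e\|=1$. ∎

## 3. Cusp forms near the boundary

There is an adjoint $\mathbf Q$-simple group $H$, with $H(\mathbf R)^0$ the product of $G$ and a compact group, in which $\Gamma$ is an arithmetic subgroup. Put $N=\dim H$. The adjoint action embeds $\Gamma$ in $\mathrm{GL}(N,\mathbf Z)$. The eigenvalues of $\gamma\in\Gamma$ are those of $\mathrm{Ad}_G\gamma$, together with some numbers of modulus $1$. If $\Gamma$ is not cocompact then $N=\dim G$.

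Let $\Gamma'\subset\Gamma$ be the kernel of reduction mod $3$. It is neat and normal, of index at most $3^{N^2}$. In this section we work on the manifold $M=\Gamma'\backslash D$. The word *uniform* means depending only on $G$ and $N$, and on $m$ where it occurs. The letter $C$ denotes uniform constants.

Let $\tau$ be the measure of the set of points of $M$ that are not $1$-thick.

**Lemma 3.1.** *There is a decomposition $M=\Omega\cup E$ along a closed hypersurface $\Sigma=\partial\Omega$ such that:*

(i) *$\Omega$ is compact, and $E$ is diffeomorphic to $\Sigma\times[1,\infty)$;*

(ii) *$\Omega$ contains every $1$-thick point, and the injectivity radius of $M$ is uniformly bounded below on $\Omega$;*

(iii) *$\Sigma$ has uniformly bounded geometry and a collar of uniform width, and $\mathrm{vol}(\Sigma)\le C\tau$.*

*If $M$ is compact, $E$ and $\Sigma$ are empty.*

*Proof:* Write $d_\gamma(x)=d(x,\gamma x)$, and choose $\varepsilon\le1$ smaller than the Margulis constant. If $d_\gamma(x)<\varepsilon$, the eigenvalues of $\gamma$ have modulus at most $e^{C\varepsilon}$. Only finitely many monic integral polynomials of degree $N$ have all their roots of modulus at most $2$. So by Kronecker's theorem we can fix a uniform $\varepsilon$ for which these eigenvalues must be roots of unity. If $\gamma\in\Gamma'$, it is then unipotent.

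For fixed $x$, the elements of $\Gamma'$ with $d_\gamma(x)<\varepsilon$ generate a virtually nilpotent group, by the Margulis lemma. Its Zariski closure is generated by unipotent elements, so it is connected, nilpotent and hence unipotent. It therefore lies in the unipotent radical $U$ of a minimal parabolic subgroup of $G$.

Write $G=UAK$, where $K$ is the stabiliser of $x$. Choose a one-parameter group $a_s$ in $A$ such that $a_s^{-1}ua_s\to1$ as $s\to\infty$ for all $u\in U$. All pairs $(x,U)$ are conjugate under $G$, so this choice can be made once and for all. For $u\in U\setminus\{1\}$ the function
$$s\longmapsto d_u(a_sx)=d(x,a_s^{-1}ua_s\,x)$$
is positive and convex and tends to $0$, so its derivative at $s=0$ is negative.

By compactness there is a uniform $s_0$ such that $d_u(x)\le\varepsilon$ implies $d_u(a_{s_0}x)\le\varepsilon/4$. Hence the derivative at $s=0$ is at most $-\varepsilon/(4s_0)$ whenever $\varepsilon/2\le d_u(x)\le\varepsilon$.

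Now take a smooth function $h$ on $[0,\infty)$ with $h'<0$ on $[0,\varepsilon)$, $h=0$ on $[\varepsilon,\infty)$ and $h(\varepsilon/2)=4$. Define a smooth function on $M$ by
$$\psi(x)=\sum_{\gamma\in\Gamma'\setminus\{1\}}h\big(d_\gamma(x)\big).$$
Every nonzero term increases along $a_sx$, so $\psi$ has no critical points where it is positive. Since $d_{\gamma^j}\le jd_\gamma$, the function $\psi$ tends to infinity as the injectivity radius tends to $0$. As $M$ has finite volume, $\psi$ is proper.

On $\{\psi<4\}$ we have $d_\gamma>\varepsilon/2$ for all $\gamma\neq1$. On that set the number of nonzero terms, and hence every derivative of $\psi$, is uniformly bounded. If $\frac12\le\psi\le3$, some term is uniformly bounded below, and so is the corresponding value of $|h'|$. Thus $|\nabla\psi|$ is uniformly bounded below there.

The sets $\Omega=\{\psi\le1\}$, $\Sigma=\{\psi=1\}$ and $E=\{\psi\ge1\}$ have the stated properties. The bound on $\mathrm{vol}(\Sigma)$ holds because no point of the collar $\{\frac12<\psi<3\}$ is $1$-thick. If $M$ is compact there are no nontrivial unipotent elements, and $\psi=0$. ∎

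Write $\rho'_m$ for the density of $S_m(\Gamma')$. By (ii) and the mean value inequality,
$$\rho'_m\le C\quad\text{on }\Omega. \tag{1}$$
That argument gives nothing on $E$, where the injectivity radius tends to $0$. There we bound the integral instead.

**Proposition 3.2.** *For each $m\ge1$ we have $\displaystyle\int_E\rho'_m\le C\tau$.*

*Proof:* We may assume that $M$ is not compact. Put $V=H^0(\check D,(1-m)K_{\check D})^*$. Evaluation embeds the $(m-1)$-st power of the canonical bundle of $D$ equivariantly in $D\times V$.

The space $V$ has a $G$-invariant Hermitian form $Q$, in general indefinite, which is positive on this line subbundle. To obtain it, take an inner product invariant under the compact form of $G$, twist it by the symmetry at $o$, and change the sign if necessary.

Let $\mathcal V$ be the flat bundle on $M$ defined by $V$. For estimates we give $\mathcal V$ a positive definite metric coming from a $G$-invariant metric on the bundle $D\times V$. The form $Q$ is flat, and it is bounded in this metric.

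Each $f\in S_m(\Gamma')$ is now a holomorphic, and therefore closed, $n$-form with values in $\mathcal V$. After scaling $Q$ we have
$$i^{n^2}Q(f\wedge f)=|f|^2\mu ,$$
where $Q$ is conjugate-linear in its second argument.

Consider the Laplacian on $\mathcal V$-valued $n$-forms on $\Sigma$, and let $\Lambda$ be the span of its eigenforms of eigenvalue at most $1$. By Lemma 3.1(iii) and local elliptic estimates, the density of $\Lambda$ is uniformly bounded. So $\dim\Lambda\le C\tau$.

Let $S^0\subset S_m(\Gamma')$ consist of the forms whose pull-back to $\Sigma$ is orthogonal to $\Lambda$. It has codimension at most $C\tau$. We claim that
$$\int_E|f|^2\le C\int_\Sigma|f|^2\qquad\text{for all }f\in S^0. \tag{2}$$

The pull-back $f_\Sigma$ is closed and orthogonal to $\Lambda$. Hence $f_\Sigma=d\eta$ with $\eta=d^*\Delta^{-1}f_\Sigma$, and
$$\|\eta\|_{L^2(\Sigma)}\le\|f_\Sigma\|_{L^2(\Sigma)} .$$
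The set $\{\psi>\frac12\}$ is the product of $\Sigma$ and an interval, so $\eta$ extends to a primitive $\tilde\eta$ of $f$ on this set. Take a cut-off function $\chi$ supported there and equal to $1$ on $E$. Then $\alpha=d(\chi\tilde\eta)$ is exact on $M$ and equal to $f$ on $E$.

We have no control over the growth of $\tilde\eta$, but none is needed. By [Bo, Theorem 5.2], the inclusion of the compactly supported forms in the complex of rapidly decreasing $\mathcal V$-valued forms induces an isomorphism on cohomology. Since $f$ is a cusp form, we can write $f=c+d\beta$, with $c$ closed and compactly supported, and with $\beta$ and $d\beta$ rapidly decreasing.

Now $\int_MQ(\alpha\wedge c)=0$, because $\alpha$ is exact. Also $\int_MQ(\alpha\wedge d\beta)=0$, because $\alpha$ is closed, $M$ is complete, and $\alpha$, $\beta$, $d\beta$ are square-integrable. Applying Stokes' theorem on $\Omega$ we obtain
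$$0=\int_MQ(\alpha\wedge f)=\int_EQ(f\wedge f)+\int_\Sigma Q(\eta\wedge f_\Sigma).$$
The Cauchy–Schwarz inequality gives (2).

Sum (2) over an orthonormal basis of $S^0$. The orthogonal complement of $S^0$ contributes at most its dimension to $\int_E\rho_m'$. Using (1), we get
$$\int_E\rho'_m\le C\int_\Sigma\rho'_m+\mathrm{codim}\,S^0\le C\tau .\qquad ∎$$

**Proposition 3.3.** *If $N$ is bounded and $M$ converges to $D$, then $\dim H^p(M,\mathbf C)=o(\mu(M))$ for $p\ne n$.*

*Proof:* We have $H^p(M)=H^p(\Omega)$. This is the space of closed and coclosed $p$-forms on $\Omega$ satisfying the absolute boundary condition. By Lemma 3.1 and elliptic estimates up to the boundary, its density is uniformly bounded.

If $x$ is $(R+1)$-thick then $B(x,R)\subset\Omega$, so the density at $x$ is at most $\epsilon(R)$ by Lemma 2.3(iii). Integrate, let $i\to\infty$, and then let $R\to\infty$. ∎

## 4. Forms of canonical weight

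Let $\bar M$ be a smooth projective toroidal compactification of $M$, with normal crossing boundary $B$, and put $L=K_{\bar M}+B$. We use the following facts from [Mu].

- The bundle $L$ is nef and big, and $L^n=\mu(M)$.
- The invariant metric extends to a semipositive singular metric on $L$, with logarithmic growth along $B$.
- $S_m(\Gamma')=H^0\big(\bar M,K_{\bar M}+(m-1)L\big)$.

The map $\bar M\dashrightarrow Y$ has degree $I=[\Gamma:\Gamma']$. Hence $I\,\mathrm{vol}(K_Y)\le\mathrm{vol}(K_{\bar M})\le L^n=Iv$, that is,
$$\mathrm{vol}(K_Y)\le v. \tag{3}$$

**Theorem 4.1.** *If $X$ converges to $D$ then*
$$\int_X|\rho_1-b_1|=o(v).$$
*In particular $p_g(Y)\sim v/c_1(\check D)^n$.*

*Proof:* Passing to subsequences, we may assume that $N$ is bounded or that $N\to\infty$. The first two steps deal with bounded $N$, which includes all lattices that are not cocompact.

*1. The neat subgroup.*

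The manifolds $M$ also converge to $D$. Put $v'=\mu(M)$. By (1) and Proposition 3.2, for each $m\geq1$ and each $R$,
$$\int_{\{x\text{ not }R\text{-thick}\}}\rho'_m=o(v'). \tag{4}$$
Together with Lemma 2.3(i) and (ii), this gives
$$\dim S_m(\Gamma')=(b_m+o(1))\,v'\qquad\text{for }m\ge2 .$$

The function $P(m)=\chi(\bar M,K_{\bar M}+(m-1)L)$ is a polynomial of degree $n$. By Kawamata–Viehweg vanishing it equals $\dim S_m(\Gamma')$ for $m\ge2$. Any polynomial of degree $n$ satisfies
$$P(1)=\sum_{j=1}^{n+1}(-1)^{j-1}\binom{n+1}{j}P(1+j).$$
By Proposition 2.2 the numbers $b_m$ satisfy the same identity. Therefore
$$\chi(\bar M,K_{\bar M})=(b_1+o(1))\,v'.$$

Holomorphic forms on $\bar M$ inject into the cohomology of $M$. So for $q\ge1$, Proposition 3.3 gives
$$h^q(K_{\bar M})=h^{n-q,0}(\bar M)\le\dim H^{n-q}(M,\mathbf C)=o(v').$$
Hence $\int_M(\rho'_1-b_1)=o(v')$. By (4) and Lemma 2.3(i), the positive part of $\rho'_1-b_1$ also has integral $o(v')$. It follows that $\int_M|\rho'_1-b_1|=o(v')$.

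*2. Descent to $\Gamma$.*

We may assume that the index $I$ is constant. By step 1 there are subsets of $M_i$, of proportion tending to $1$, on which $\rho'_1\to b_1$ uniformly and whose images in $X_i$ are $R_i$-thick, for some $R_i\to\infty$.

Let $x_i$ be any sequence of points of these subsets. Choose unit vectors $e_i\in S_1(\Gamma_i')$ with $|e_i(x_i)|^2=\rho_1'(x_i)$. The translates of $x_i$ under $\Gamma_i/\Gamma_i'$ are more than $2R_i$ apart. By Lemma 2.4 the translates of $e_i$ are therefore asymptotically orthogonal. By the same lemma and the mean value inequality, $|e_i(\sigma x_i)|\to0$ for $\sigma\ne1$.

So the form $F_i=\sum_\sigma\sigma^*e_i$ lies in $S_1(\Gamma_i)$, its norm on $X_i$ tends to $1$, and $|F_i(x_i)|^2\to b_1$. With Lemma 2.3(i), this shows that $\rho_1\to b_1$ uniformly outside a set of measure $o(v)$.

Finally, $\rho_1\le I\rho'_1$ everywhere. By step 1 the integral of $\rho_1$ over the exceptional set is therefore $o(v)$.

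*3. Lattices with $N\to\infty$.*

These lattices are cocompact, and $N$ is comparable with the degree of the trace field. We use a theorem of Frączyk, Hurtado and Raimbault [FHR]: there are constants $c,C>0$, depending only on $G$, such that the points of $X$ that are not $cN$-thick have measure at most $Ce^{-cN}v$. In this step all constants depend only on $G$.

Suppose that a conjugate of $\gamma\in\Gamma$ lies within $c'N^{-2}$ of $1\in G$, where $c'$ is small. The eigenvalues of $\mathrm{Ad}_G\gamma$ are algebraic integers of degree at most $N$ and of Mahler measure at most $1+Cc'N^{-2}$. By Dobrowolski's bound [Do] they are roots of unity. Their orders are at most $2N^2$ and they lie within $Cc'N^{-2}$ of $1$, so they equal $1$. Since $\gamma$ is semisimple, $\gamma=1$.

By packing, at most $CN^{2\dim G}$ elements of $\Gamma$ move a given point by at most $2$. The mean value inequality then bounds the density of the harmonic forms on the orbifold $X$ by $CN^{2\dim G}$. So the points that are not $cN$-thick carry mass $o(v)$. By Lemma 2.3(iii), $h^{n,q}(X)=o(v)$ for $q\ge1$.

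Take an even Schwartz function $\phi$ with $\phi(0)=1$, whose Fourier transform has support so small that $\phi(\sqrt\Delta)$ has propagation at most $1$. The supertrace of this operator on $(n,*)$-forms is $\sum_q(-1)^qh^{n,q}(X)$.

The pointwise supertrace is $O(N^{2\dim G})$ everywhere. At $1$-thick points it is a constant independent of $\Gamma$. This constant is $b_1$, by Hirzebruch proportionality applied to a compact quotient all of whose points are $1$-thick.

Hence $\dim S_1(\Gamma)=(b_1+o(1))v$, and we finish as in step 1. ∎

## 5. The canonical map and the canonical metric

**Proposition 5.1.** *Suppose that $X$ converges to $D$. Let $W\subset S_1(\Gamma)$ be subspaces with $\dim W\sim p_g(Y)$. Then, far enough along the sequence, the map $\varphi$ defined by $W$ is birational onto its image $Z$. Moreover*
$$\deg Z\sim\mathrm{vol}(K_Y)\sim v .$$

*Proof:* Let $K_W(z,w)=\sum_jf_j(z)\overline{f_j(w)}$ be the reproducing kernel of $W$, and let $\rho_W$ be its density. We have $\rho_W\le\rho_1$, and their integrals differ by $o(v)$. So Theorem 4.1 gives $\int_X|\rho_W-b_1|=o(v)$.

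Let $A_i\subset X_i$ be the set of $R_i$-thick points $x$ such that
$$\int_{B(x,R_i)}|\rho_W-b_1|\le1/R_i .$$
If $R_i\to\infty$ slowly enough, Fubini's theorem and Markov's inequality show that $\mu(A_i)\sim v$.

Take any sequence $x_i\in A_i$, and move $x_i$ to $o$ by an element of $G$. The kernels $K_W$ are locally bounded on $D\times D$ by Lemma 2.3(i). Every limit is holomorphic in $(z,\bar w)$ and agrees with $K_D$ on the diagonal. Therefore
$$K_W\longrightarrow K_D\quad\text{locally uniformly, with all derivatives.} \tag{5}$$
In particular $\varphi$ is defined on $A_i$ for large $i$. The pull-back of the Fubini–Study form is $\theta=i\partial\bar\partial\log K_W(z,z)$, and by (5) it tends to $\omega$ uniformly on $A_i$.

We claim that $\varphi$ is injective on $A_i$ for large $i$. If not, there are points $x_i\ne y_i$ of $A_i$ with $\varphi(x_i)=\varphi(y_i)$. After passing to a subsequence there are two cases.

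Suppose first that $d(x_i,y_i)\to\infty$. The evaluation functionals at $x_i$ and $y_i$ are proportional. So one unit vector $e_i\in W$ maximises both $|e_i(x_i)|^2$ and $|e_i(y_i)|^2$, and both maxima tend to $b_1$. By Lemma 2.4, $e_i$ has more than half of its mass in each of two disjoint balls, which is impossible.

Otherwise we may lift so that $x_i=o$ and $y_i\to y\in D$. By (5), the evaluation functionals at $o$ and $y$ on the Bergman space of $D$ are proportional. That space contains all polynomial $n$-forms, so $y=o$.

Choose $w_1,\dots,w_n\in D$ such that the functions $K_D(z,w_j)/K_D(z,o)$ are coordinates at $o$. By (5), for large $i$ the functions $K_W(z,w_j)/K_W(z,o)$ separate the points of a fixed neighbourhood of $o$. They are ratios of elements of $W$, so this contradicts $\varphi(x_i)=\varphi(y_i)$. The claim follows.

Thus $\dim Z=n$, and
$$\deg Z\ \ge\ \int_{A_i}(\theta/2\pi)^n=(1-o(1))\,v .$$
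On the other hand, the top self-intersection of the moving part of $|W|$ is at most $\mathrm{vol}(K_Y)$. So by (3)
$$\deg\varphi\cdot\deg Z\le\mathrm{vol}(K_Y)\le v .$$
Hence $\deg\varphi=1$ for large $i$, and the asymptotic formulae follow. ∎

**Theorem 5.2.** *Let $D$ be an irreducible bounded symmetric domain of rank at least $2$. For all but finitely many conjugacy classes of lattices $\Gamma\subset G$, the canonical map of $\Gamma\backslash D$ is birational. As $\Gamma$ runs through the conjugacy classes, the canonical image $Z$ satisfies*
$$\deg Z\sim\mathrm{vol}(K_Y)\sim c_1(\check D)^n\,p_g(Y)\sim v .$$
*The same holds for the irreducible congruence lattices on any bounded symmetric domain of rank at least $2$.*

*Proof:* By Proposition 2.1, every sequence of distinct conjugacy classes converges to $D$. Apply Theorem 4.1, and Proposition 5.1 with $W=S_1(\Gamma)$. ∎

A variety $Y$ of general type carries a canonical singular Kähler–Einstein metric $\omega_Y$, which depends only on its function field ([EGZ], [BEGZ]). It is smooth on a Zariski open set, where $\mathrm{Ric}\,\omega_Y=-\omega_Y$. Its volume form defines a semipositive singular metric on $K_Y$, and $\int(\omega_Y/2\pi)^n=\mathrm{vol}(K_Y)$.

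**Theorem 5.3.** *If $X$ converges to $D$, and in particular in the situation of Theorem 5.2, then*
$$\frac1v\int_X|\omega_Y-\omega|_\omega\longrightarrow0 .$$

*Proof:* Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\omega_Y$ with respect to $\omega$. They are defined almost everywhere. Write $a$ for their arithmetic mean and $J$ for their product.

Pull back to $\bar M$. The volume forms $\omega^n$ and $\omega_Y^n$ define plurisubharmonic weights $\phi_0$ and $\phi_1$ on $L=K_{\bar M}+B$, with $e^{\phi_1-\phi_0}=J$. The weight $\phi_0$ has full Monge–Ampère mass, because $\mu(M)=L^n$. The comparison principle [BEGZ, §2] therefore gives
$$\int_{\{J>1\}}\omega_Y^n\le\int_{\{J>1\}}\omega^n ,$$
so $J\le1$ almost everywhere.

The mass of a non-pluripolar product of positive currents in a nef class is at most the corresponding intersection number [BEGZ, §1]. Hence $\int\omega_Y\wedge\omega^{n-1}\le\int\omega^n$. In other words, the mean value of $a$ is at most $1$.

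The mean value of $J$ is $\mathrm{vol}(K_Y)/v$, which tends to $1$ by Proposition 5.1. Since $a\ge J^{1/n}\ge J$, both $a$ and $J$ tend to $1$ in mean. Equality holds between the arithmetic and geometric means only when all the $\lambda_j$ are equal, so each $\lambda_j$ tends to $1$ in measure. Finally
$$\sum_j|\lambda_j-1|=n(a-1)+2\sum_j\max(1-\lambda_j,0).$$
The first term has mean at most $0$. The second is bounded and tends to $0$ in measure. ∎

Theorems 5.2 and 5.3 apply to the moduli spaces of polarised abelian varieties of any fixed dimension $g\ge2$. They also apply to the orthogonal modular varieties of any fixed dimension $n\ge3$, among them the moduli spaces of polarised K3 surfaces. We finish with the case from which we started.

**Corollary 5.4.** *For all sufficiently large $t$, the ratios of cusp forms of weight $3$ for the paramodular group $\Gamma_t$ generate the function field of $\mathcal A_t$. In particular $\mathcal A_t$ is of general type. If $Y_t$ is a smooth projective model and $\nu(t)=t^2\prod_{p\mid t}(1+p^{-2})$, then as $t\to\infty$*
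$$p_g(Y_t)\sim\frac{\nu(t)}{2880},\qquad \mathrm{vol}(K_{Y_t})\sim\frac{3\,\nu(t)}{160}.$$

*Proof:* The canonical weight is $3$, and $\check D$ is the quadric threefold, for which $c_1^3=54$. The covolume of $\Gamma_t$ is $\nu(t)$ times that of $\mathrm{Sp}(4,\mathbf Z)$. For the latter group the forms of even weight $k$ have dimension asymptotic to $k^3/8640$. Hence
$$v=\frac{3!\cdot3^3}{8640}\,\nu(t)=\frac{3\,\nu(t)}{160}.$$
This tends to infinity, so each conjugacy class contains only finitely many of the $\Gamma_t$, and Theorem 5.2 applies. ∎

For $t=p^2$ the forms constructed in [GS] give $\mathrm{vol}(K_{Y_t})\ge\nu(t)/1440$. Asymptotically the true value is $27$ times as large.
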